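\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\vspace*{1.0cm}
\centerline{\LARGE \bf The gap of a quantum Ising antiferromagnet}
\vspace*{0.15cm}
\centerline{\LARGE \bf with arbitrary couplings}
\vspace*{0.25cm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine the excitation gap $\Delta$ of the Ising model in a transverse field $\Gamma$, for any matrix of couplings, up to an explicit error. If $-\lambda$ is the least eigenvalue of the matrix and $\rho$ is the largest Euclidean norm of a row, then
$|\Delta^2-4\Gamma(\Gamma-\lambda)_+|\le 64\,\Gamma^{2/3}\rho^{4/3}$.
The number of spins does not enter. Neither do the positive (antiferromagnetic) eigenvalues, which may be arbitrarily large and numerous. The lower bound on $\Delta$ also holds in arbitrary longitudinal fields. This gives the gap and the quantum critical point of every model with $\rho\to0$, including the infinite range antiferromagnets and the antiferromagnet on any regular graph of large degree.
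\end{abstract}

\vskip 1 cm
\noindent
Whether a quantum antiferromagnet has a gap is an old question, and the Ising model in a transverse field is the simplest setting in which to ask it \cite{books}. Chakrabarti and Inoue \cite{CI} proposed an infinite range version, obtained its thermodynamics from two sublattice magnetisations, and inferred a gap from the specific heat. Random fields and random bonds were added later \cite{CDI,CIC}, and mean field thermodynamics has since been extended to dense graphs and to strongly long range couplings \cite{dense}. The gap is a finer quantity, being a difference of order one between two extensive energies. For Hamiltonians that depend only on the total spin it follows from spin wave theory \cite{LMG}, which Manai and Warzel made rigorous in the limit of many spins \cite{MW23}. Without permutation symmetry, Rayudu and Takahashi proved a gap for Lee--Yang Hamiltonians in a uniform longitudinal field \cite{RT}; that class excludes frustrated Ising couplings. For general couplings, the closest result known to us is the susceptibility bound of Manai and Warzel \cite{MW26}. At zero temperature it reads $\chi\le1/(\Gamma-w)$ for $\Gamma>w$, where $w$ is the largest minus the smallest eigenvalue of the coupling matrix. A condition on $w$ is poorly suited to antiferromagnets, whose large eigenvalues ought to stiffen the paramagnet. Even for classical spins, a single such eigenvalue calls for special methods \cite{MS}.

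We prove here that the spin wave value of the gap, which involves only the least eigenvalue, is correct for every coupling matrix, with an error controlled by the row norms alone. No symmetry, geometry, sign condition or bound on the operator norm is assumed. The main new step is a maximum principle showing that evolution in imaginary time preserves a form of log-concavity of the wave function.

Consider $N$ spins with Pauli matrices $X_i,Y_i,Z_i$ and Hamiltonian
\begin{equation}\label{H}
H=\sum_{i<j}J_{ij}Z_iZ_j-\sum_ih_iZ_i-\Gamma\sum_iX_i ,\qquad \Gamma>0,
\end{equation}
where $J$ is real and symmetric with zero diagonal. Positive entries are antiferromagnetic. By the Perron--Frobenius theorem the ground state $\psi_0$ is unique and positive in the $Z$ basis. Let $E_0$ be its energy and $\Delta$ the distance to the next level. Put
\[
\lambda=-\lambda_{\min}(J)\ge0,\qquad \rho^2=\max_i\sum_jJ_{ij}^2,\qquad x_+=\max(x,0).
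\]
Our result is the following. \emph{For every $N$ and every $J$ with $\rho\le\Gamma/8$,}
\begin{align}
\Delta^2&\ge4\Gamma(\Gamma-\lambda)-9\,\Gamma^{2/3}\rho^{4/3}&&\text{\emph{for all fields }}h_i,\label{low}\\
\Delta^2&\le4\Gamma(\Gamma-\lambda)_++16\,\Gamma^{2/3}\rho^{4/3}&&\text{\emph{for }}h=0.\label{up}
\end{align}
\emph{Both inequalities hold with no restriction on $\rho$ if the constants $9$ and $16$ are replaced by $64$.} The last assertion is immediate for $\rho>\Gamma/8$: the right side of \eqref{low} is then negative, and we shall see that $\Delta\le2\Gamma$ at $h=0$. In the proof we set $\Gamma=1$ and assume $J\ne0$, the case $J=0$ being trivial.

The lower bound rests on splitting the couplings into a nearly positive semidefinite part, which may be very large, and a remainder. \emph{Suppose that $J_{ij}=P_{ij}-F_{ij}$ for $i\ne j$, where $F$ is positive semidefinite and $P$ is symmetric with zero diagonal. Suppose that $P\ge-\tau$ as a matrix for some $\tau>0$, that the rows of $P$ have Euclidean norm at most $r$, and that}
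\begin{equation}\label{g}
g:=\tau+\tfrac12\tau^2+3r^2\le\tfrac14 .
\end{equation}
\emph{Then, for all fields $h_i$,}
\begin{equation}\label{split}
\Delta^2\ge4\,\bigl(1-\|F\|-g-g^2\bigr).
\end{equation}
We prove this in three steps. We write $H_P$ for \eqref{H} with $J$ replaced by $P$. For $\sigma\in\{\pm1\}^N$ we write $\sigma^k$ for $\sigma$ with spin $k$ reversed, and $\nabla_kf(\sigma)=f(\sigma^k)-f(\sigma)$.

\medskip
The first step is to find a class of wave functions that is preserved by $e^{-tH_P}$. For a positive function $\psi$ and $i\ne j$, define
\[
w_i(\sigma)=\frac{\psi(\sigma^i)}{\psi(\sigma)},\qquad
A_{ij}(\sigma)=\frac{\psi(\sigma)\psi(\sigma^{ij})}{\psi(\sigma^i)\psi(\sigma^j)},\qquad
D_{ij}=1-A_{ij},
\]
and put $D_{ii}=0$. Thus $\nabla_jw_i=-w_iD_{ij}$ for $i\ne j$. Let $\cC_g$ be the set of positive $\psi$ for which $D(\sigma)+g$ is positive definite at every $\sigma$. Matrices of this kind occur in the trickle-down method for classical Markov chains \cite{trickle}. The class $\cC_g$ contains the positive constants. It is closed under multiplication by $e^{\xi\cdot\sigma}$ for any $\xi\in\mathbb R^N$, since this leaves $D$ unchanged. We claim that
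\begin{equation}\label{inv}
e^{-tH_P}\,\cC_g\subset\cC_g\qquad(t\ge0).
\end{equation}
This is a discrete analogue of the preservation of log-concavity in a convex potential \cite{BL}, and the proof is a matrix maximum principle in the manner of Hamilton \cite{Ham}.

If $\partial_t\psi=-H_P\psi$, then $\partial_t\log\psi=\sum_kw_k-V$, where $V$ is the classical energy in $H_P$. Taking the second difference in the directions $i,j$ gives
\[
\partial_t\log A_{ij}=-4P_{ij}\sigma_i\sigma_j+\sum_k\bigl[w_k(\sigma)+w_k(\sigma^{ij})-w_k(\sigma^i)-w_k(\sigma^j)\bigr].
\]
Here and below, omitted arguments are $\sigma$. For $k\ne i,j$ we have $w_k(\sigma^i)=w_kA_{ik}$ and $w_k(\sigma^{ij})=w_kA_{ik}A_{jk}A_{ij}(\sigma^k)/A_{ij}$. For $k=i$ the four terms, in order, are $w_i$, $1/(w_iA_{ij})$, $1/w_i$ and $w_iA_{ij}$. Substitution yields
\begin{align}
\partial_tD_{ij}={}&4P_{ij}\sigma_i\sigma_j(1-D_{ij})-D_{ij}\Bigl(\frac1{w_i}+\frac1{w_j}\Bigr)\nonumber\\
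&+\sum_kw_k\Bigl[\mathbf 1_{k\ne i,j}\,A_{ik}A_{jk}D_{ij}(\sigma^k)-D_{ik}D_{jk}-D_{ij}(1-D_{ik}-D_{jk})\Bigr].\label{evol}
\end{align}
Suppose that $\psi$ leaves $\cC_g$ for the first time at some $t>0$. At that time $D+g\ge0$ at every configuration. There are also a configuration $\sigma$ and a unit vector $y$ with $D(\sigma)y=-gy$ and $y\cdot(\partial_tD)y\le0$. We multiply \eqref{evol} by $y_iy_j$, sum over $i\ne j$, and show that the result is positive.

Fix $k$, and put $s_k=\sum_iD_{ik}y_i^2$ and $n_k=\sum_iD_{ik}^2y_i^2$. The second and third terms in the square bracket contribute $n_k-g^2y_k^2$ and $g-2gs_k$. The first contributes $z\cdot D(\sigma^k)z$, where $z_i=A_{ik}y_i$ for $i\ne k$ and $z_k=0$. Since $A_{ik}(\sigma^k)=1/A_{ik}$, the $k$th component of $D(\sigma^k)z$ is $-(Dy)_k=gy_k$. We test $D(\sigma^k)+g\ge0$ on the vector obtained from $z$ by setting its $k$th component to $-y_k$. Using $|z|^2=1-y_k^2-2s_k+n_k$, this gives
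\[
z\cdot D(\sigma^k)z\ \ge\ gy_k^2-g|z|^2=-g+2gy_k^2+2gs_k-gn_k .
\]
The bracket therefore contributes at least $g(2-g)y_k^2+(1-g)n_k$. The term in $1/w_i+1/w_j$ contributes $2g\sum_ky_k^2/w_k$. The term in $P$ contributes at least $-4\tau-4\sum_{i,k}|P_{ik}D_{ik}y_iy_k|$, and
\[
4|P_{ik}D_{ik}y_iy_k|\le(1-g)\,w_kD_{ik}^2y_i^2+\frac{4P_{ik}^2\,y_k^2}{(1-g)\,w_k}.
\]
After summation, the first term on the right is cancelled by the terms in $n_k$. Hence
\[
y\cdot(\partial_tD)y\ \ge\ -4\tau+\sum_ky_k^2\Bigl[g(2-g)\,w_k+\Bigl(2g-\frac{4r^2}{1-g}\Bigr)\frac1{w_k}\Bigr].
\]
Let $g_0=\tau+\tau^2/2$. By \eqref{g}, the coefficients of $w_k$ and $1/w_k$ are at least $g_0(2-g_0)$ and $2g_0$. Each bracket is thus at least $4g_0\sqrt{1-g_0/2}$, whatever the value of $w_k$. This exceeds $4\tau$, because
\[
\frac{g_0^2}{\tau^2}\Bigl(1-\frac{g_0}2\Bigr)=1+\frac\tau2-\frac{\tau^2}2-\frac{3\tau^3}8-\frac{\tau^4}{16}>1\qquad(0<\tau\le\tfrac14).
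\]
We have reached a contradiction, and \eqref{inv} follows.

\medskip
The second step converts membership of $\cC_g$ into variance bounds. We need these for two different functions $L$ and $R$, which will be the amplitudes propagated from the past and from the future. Normalise them so that $\mu=LR$ is a probability distribution, and define
\begin{equation}\label{form}
\cE(f)=\frac12\sum_{\sigma,k}R(\sigma)L(\sigma^k)\bigl(\nabla_kf(\sigma)\bigr)^2 .
\end{equation}
For $L=R=\psi_0$ this equals $\av{f\psi_0,(H-E_0)f\psi_0}$, so $\Delta$ is the best constant in $\Delta\Var_\mu f\le\cE(f)$. We claim that for all $L,R\in\cC_g$, all real $f$ and all $u\in\mathbb R^N$,
\begin{align}
\delta_0\Var_\mu f&\le\cE(f),&\delta_0&=2-g,\label{poin}\\
\Var_\mu(u\cdot\sigma)&\le v_0|u|^2,&v_0&=\frac2{2-g}+\frac{4g^2}{(2-g)^2}.\label{cov}
\end{align}

We use the discrete Bochner method \cite{Boch}. Let $a_k,D^L$ and $b_k,D^R$ denote the quantities $w_k,D$ for $L$ and for $R$. For an edge $e=\{\sigma,\sigma^k\}$ of the cube, put
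\[
c_e=L(\sigma)R(\sigma^k)+L(\sigma^k)R(\sigma),\qquad m_e=\sqrt{\mu(\sigma)\mu(\sigma^k)},\qquad x_e=\frac{c_e}{m_e}\ge2 .
\]
Then $\cE(f)=\frac12\sum_ec_e(\nabla_ef)^2$. The operator $\cG=\sum_k(a_k+b_k)\nabla_k$ is an irreducible Markov generator, reversible for $\mu$, and
\begin{equation}\label{parts}
-\E_\mu[f\,\cG\phi]=\sum_ec_e\nabla_ef\,\nabla_e\phi=\E_\mu\sum_ka_k\nabla_kf\,\nabla_k\phi .
\end{equation}
For $i\ne j$ one has
\[
\mu\,(a_i+b_i)(a_j+b_j)=S_{ij}+\mu\,a_ia_jD^L_{ij}+\mu\,b_ib_jD^R_{ij}.
\]
Here $S_{ij}$ is the sum, over the four corners of the square $\{\sigma,\sigma^i,\sigma^j,\sigma^{ij}\}$, of $L$ at that corner times $R$ at the opposite one. It is positive and has the same value at all four corners. The sum of $\nabla_i\phi\,\nabla_j\phi$ over these corners is $(\nabla_i\nabla_j\phi)^2\ge0$. We may therefore drop $S_{ij}$ when expanding $\E_\mu(\cG\phi)^2$. With $z_k=a_k\nabla_k\phi$ and $z'_k=b_k\nabla_k\phi$, this leaves
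\begin{equation}\label{boch}
\E_\mu(\cG\phi)^2\ge\sum_e\kappa_e(\nabla_e\phi)^2+\E_\mu\bigl[z\cdot(D^L+g)z+z'\cdot(D^R+g)z'\bigr].
\end{equation}
The coefficient $\kappa_e$ is the sum of $\mu\,[(a_k+b_k)^2-g(a_k^2+b_k^2)]$ over the two ends of $e$, that is,
\[
\kappa_e=\bigl(\mu(\sigma)+\mu(\sigma^k)\bigr)\bigl[(1-g)x_e^2+2g\bigr]\ge2m_e\bigl[(1-g)x_e^2+2g\bigr].
\]
All three terms on the right of \eqref{boch} are nonnegative. Choose $\phi$ with $-\cG\phi=f-\E_\mu f$. Then \eqref{parts}, the Cauchy--Schwarz inequality and \eqref{boch} give
\begin{equation}\label{BLi}
\Var_\mu f\le\sum_e\frac{c_e^2}{\kappa_e}(\nabla_ef)^2\le\frac12\sum_em_e\,\zeta(x_e)(\nabla_ef)^2,
\qquad\zeta(x)=\frac{x^2}{(1-g)x^2+2g}.
\end{equation}
For $x\ge2$ and $g\le\frac14$ we have $\zeta(x)\le x/(2-g)$, which proves \eqref{poin}.

For \eqref{cov} we need a bound on the sum of $c_e$ over the edges in a given direction $k$. Let $\pi_{\alpha\beta}$ be the sum, over the other spins, of $L|_{\sigma_k=\alpha}\,R|_{\sigma_k=\beta}$. The required sum is $\pi_{+-}+\pi_{-+}$. Replacing $L,R$ by $Le^{\xi\cdot\sigma},Re^{-\xi\cdot\sigma}$ changes neither $\mu$ nor $D^L,D^R$, and it multiplies $\pi_{+-}/\pi_{-+}$ by $e^{4\xi_k}$. We may thus assume $\pi_{+-}=\pi_{-+}$ for all $k$ at once.

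Let $\E'$ and $\Var'$ refer to $\mu$ conditioned on $\sigma_k=+1$. Equations \eqref{parts} and \eqref{boch} also hold on this face of the cube. Apply them with $f=a_k$ and the corresponding $\phi$, setting $z_k=0$. We have $\nabla_ja_k=-a_kD^L_{jk}$. The Cauchy--Schwarz inequality for the positive form $D^L+g$ gives $(D^Lz)_k^2\le g\,z\cdot(D^L+g)z$. Therefore
\[
\Var'a_k=-\E'\bigl[a_k(D^Lz)_k\bigr]\le\bigl(g\,\E'[a_k^2]\,\Var'a_k\bigr)^{1/2}.
\]
It follows that $\Var'a_k\le\frac g{1-g}(\E'a_k)^2$, and the same holds for $b_k$. Hence $\E'[a_kb_k]\ge\frac{1-2g}{1-g}\,\E'a_k\,\E'b_k$. Now $\pi_{-+}$, $\pi_{+-}$ and $\pi_{--}$ are $\pi_{++}$ times $\E'a_k$, $\E'b_k$ and $\E'[a_kb_k]$ respectively, and $\pi_{++}+\pi_{--}=1$. So
\[
\sum_{e\parallel k}c_e=2\sqrt{\pi_{+-}\pi_{-+}}\le\sqrt{\frac{1-g}{1-2g}}\le1+g,
\qquad\text{while}\quad\sum_{e\parallel k}m_e\le\frac12 .
\]
The function $\zeta$ is concave on $[2,\infty)$, with $\zeta(2)=2/(2-g)$ and $\zeta'(2)=2g/(2-g)^2$. Thus $m_e\zeta(x_e)\le[\zeta(2)-2\zeta'(2)]m_e+\zeta'(2)c_e$, and both coefficients are positive. Inserting this in \eqref{BLi} with $f=u\cdot\sigma$ gives $\Var_\mu f\le[\zeta(2)+2g\zeta'(2)]\,|u|^2$, which is \eqref{cov}.

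\medskip
The third step restores $F$ through a Hubbard--Stratonovich field that depends on imaginary time. The interpolation we use is the Gaussian localisation of classical spin systems \cite{loc}. Gaussian decompositions have been applied to the present model, for other purposes, in \cite{MW26,Vuong}.

Fix $T>0$ and a positive integer $n$. Put $\epsilon=T/n$ and $t_m=(m-\frac12)\epsilon$ for $-n<m\le n$. Take the Feynman--Kac weight of $e^{-2TH_P}$ on spin histories $\sigma(t)$, $|t|\le T$, with free ends, and multiply it by
\[
\prod_m\exp\Bigl[\frac{s\epsilon}2\,\sigma(t_m)\cdot F\sigma(t_m)+\xi_m\cdot\sigma(t_m)\Bigr],\qquad0\le s\le1,\quad\xi_m\in\mathbb R^N .
\]
Call the total weight $\Omega_s(\xi)$. After normalisation the histories form a Markov process, whose variances and covariances carry the subscript $s,\xi$.

Let $t$ differ from all the $t_m$. The law of $\sigma(t)$ is $L_tR_t/\Omega_s$, where $L_t$ and $R_t$ are the weights of the histories before and after $t$. Each arises from a constant function by evolving with $H_P$ and inserting the above factor at every $t_m$ passed. Let $\cE_t^{s,\xi}$ be the form \eqref{form} of this pair, divided by $\Omega_s$. For $s=0$, \eqref{inv} shows that $L_t,R_t\in\cC_g$, so \eqref{poin} and \eqref{cov} hold for all $\xi$ and $t$.

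Writing $f$ for $f(\sigma(t))$, define
\[
\gamma(s)=\sup\frac{\epsilon\sum_m\bigl|F^{1/2}\Cov_{s,\xi}(f,\sigma(t_m))\bigr|^2}{\Var_{s,\xi}f},\qquad K(s)=\exp\int_0^s\gamma ,
\]
where the supremum is over all $\xi$, all such $t$ and all nonconstant $f$. The function $\gamma$ is lower semicontinuous and at most $2TN\|F\|$, so $K$ is Lipschitz. For $0\le s'\le s$, let $\E_\theta$ average over independent centred Gaussian vectors $\theta_m$ with covariance $(s-s')\epsilon F$, and put
\[
\Phi(s')=\E_\theta\bigl[\Omega_{s'}(\xi+\theta)\Var_{s',\xi+\theta}f\bigr]\big/\Omega_s(\xi).
\]
As functions of $(s,\xi)$, the weight $\Omega$ and the unnormalised expectations of $f$ and $f^2$ solve the heat equation $\partial_s=\mathcal L$, where $\mathcal L=\frac\epsilon2\sum_m\partial_{\xi_m}\cdot F\partial_{\xi_m}$. The product rule then gives
\[
(\partial_s-\mathcal L)(\Omega\Var f)=\Omega\,\epsilon\sum_m\bigl|F^{1/2}\Cov(f,\sigma(t_m))\bigr|^2 .
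\]
Thus $\Phi'\le\gamma\Phi$, and $\Var_{s,\xi}f=\Phi(s)\le K(s)\Phi(0)$. At $s'=0$, the Gaussian integral turns $\Omega_0(\xi+\theta)$ into $\Omega_s(\xi)$. It also turns $\Omega_0\,\cE_t^{0,\xi+\theta}$ into $\Omega_s\,\cE_t^{s,\xi}$, because $L_t$ and $R_t$ involve disjoint sets of the $\theta_m$. Bounding $\Phi(0)$ by \eqref{poin} and \eqref{cov}, we obtain
\begin{equation}\label{both}
\frac{\delta_0}{K(s)}\Var_{s,\xi}f\le\cE^{s,\xi}_t(f),\qquad\Var_{s,\xi}\bigl(u\cdot\sigma(t)\bigr)\le v_0K(s)|u|^2 .
\end{equation}
By continuity the second bound also holds at the times $t_m$.

These two inequalities in turn bound $\gamma$. Let $\phi_{t'}$ be the conditional expectation of $f(\sigma(t))$ given $\sigma(t')$. For $t'>t$ the product $\phi_{t'}L_{t'}$ evolves in the same way as $L_{t'}$. Hence $\phi$ is continuous across the $t_m$, as is $\mu$, and between them
\[
\partial_{t'}\phi=\sum_ka_k\nabla_k\phi,\qquad\partial_{t'}\mu=\mu\sum_k(a_k-b_k).
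\]
These equations give $\partial_{t'}\Var\phi_{t'}=-2\cE_{t'}(\phi_{t'})$. The case $t'<t$ follows by exchanging $L$ and $R$. By \eqref{both}, $\Var\phi_{t'}\le e^{-2\delta_0|t'-t|/K}\Var f$, and so
\[
\bigl|\Cov(f,\sigma(t_m))\bigr|^2\le v_0K\,e^{-2\delta_0|t_m-t|/K}\Var f .
\]
Summing over $m$ yields $\gamma\le\|F\|v_0K\,(K/\delta_0+2\epsilon)$. Since $K\ge1$, we have $(K^{-2})'=-2\gamma K^{-2}\ge-2\|F\|v_0(1/\delta_0+2\epsilon)$ almost everywhere. Therefore
\[
\bigl(\delta_0/K(1)\bigr)^2\ge\delta_0^2-2\|F\|\,v_0\delta_0\,(1+2\epsilon\delta_0).
\]
Now take $s=1$, $\xi=0$ and $t=0$ in \eqref{both}. Let $n\to\infty$ and then $T\to\infty$. By the Trotter formula, $L_0=R_0$ converges after normalisation to $\psi_0$. Hence $\Delta^2\ge\delta_0^2-2\|F\|v_0\delta_0$. Since $v_0\delta_0\le2+\frac{16}7g^2$, this implies \eqref{split} for $\|F\|\le1$. For $\|F\|>1$ the right side of \eqref{split} is negative.

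\medskip
To deduce \eqref{low} we must choose the splitting. Put $q=\rho^{2/3}\le\frac14$. If $\lambda\le q/2$, take $P=J$, $F=0$ and $\tau=\lambda$. Otherwise define $F=(-J-q/2)_+$ by the spectral theorem, so that $\|F\|=\lambda-q/2$, and let $P$ be $J+F$ with its diagonal removed. The inequality $(x-q/2)_+\le x^2/(2q)$ gives $F_{ii}\le\rho^2/(2q)=q^2/2$. Since $J+F\ge-q/2$, we may take $\tau=(q+q^2)/2$. Since $(J+F)^2\le J^2$, the rows of $P$ have norm at most $\rho$. In both cases we take $r=\rho$, and find
\[
\tau\le\tfrac58q,\qquad\|F\|+\tau\le\lambda+\tfrac12q^2,\qquad g\le\bigl(\tfrac58+\tfrac{25}{512}+\tfrac3{16}\bigr)q<\tfrac78q .
\]
Thus \eqref{g} holds, and
\[
\|F\|+g+g^2\le\lambda+\bigl(\tfrac12+\tfrac{25}{128}+\tfrac34+\tfrac{49}{64}\bigr)q^2\le\lambda+\tfrac94q^2 .
\]
Together with \eqref{split}, this proves \eqref{low}.

\medskip
We turn to the upper bound, which comes from the standard energy-weighted sum rules. Let $h=0$, so that $\av{Z_i}=0$, where brackets denote expectation in $\psi_0$. For Hermitian $O$ put
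\[
I(O)=\av{O\psi_0,(H-E_0)O\psi_0}=\tfrac12\av{[O,[H,O]]}\ \ge\ \Delta\Var O .
\]
Write $B_i=\sum_jJ_{ij}Z_j$, $p_i=\av{X_i}\in(0,1]$ and $e_i=-\av{Z_iB_i}$. Write also $X_u=\sum_iu_iX_i$, and similarly $Y_u$ and $Z_u$. The double commutators give
\begin{align}
I(Z_u)&=2\sum_iu_i^2p_i,\label{IZ}\\
I(X_u)&=2\sum_iu_i^2e_i+2\sum_{i,j}J_{ij}u_iu_j\av{Y_iY_j},\label{IX}\\
I(Y_u)&=2\sum_iu_i^2(p_i+e_i)+2\sum_{i,j}J_{ij}u_iu_j\av{X_iX_j}.\label{IY}
\end{align}
Applying \eqref{IZ} to $Z_i$ and to $B_i$ gives $\Delta\le2$ and $\av{B_i^2}\le2\rho^2/\Delta$.

We first show that each spin is nearly polarised. Replacing spin $i$ by the state with $X_i=1$, while keeping the reduced state of the other spins, cannot lower the energy. Hence $1-p_i\le e_i$. The projector $\Pi=(1-X_i)/2$ commutes with $B_i$ and satisfies $Z_i=\Pi Z_i+Z_i\Pi$. So $e_i\le2\av\Pi^{1/2}\av{B_i^2}^{1/2}\le(2e_i\av{B_i^2})^{1/2}$, and
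\begin{equation}\label{eta}
1-p_i\le e_i\le\eta:=4\rho^2/\Delta .
\end{equation}

Next we bound the transverse correlations without using $\|J\|$. Let $w_i$ and $D$ be those of $\psi_0$, and let $\E$ average over $\psi_0^2$. For $i\ne j$ we have $\av{Y_iY_j}=-\E[\sigma_i\sigma_jw_iw_jA_{ij}]$. The substitution $\sigma\to\sigma^i$ shows that this also equals $\E[\sigma_i\sigma_jw_iw_j]$. Averaging the two expressions gives $\av{Y_iY_j}=\frac12\E[\sigma_i\sigma_jw_iw_jD_{ij}]$. Since $\E w_j=p_j\le1$ and $w_i\psi_0=X_i\psi_0$, the Cauchy--Schwarz inequality yields
\[
\sum_{j\ne i}\av{Y_iY_j}^2\le\frac14\sum_{j\ne i}\E\bigl[w_j(\nabla_jw_i)^2\bigr]\le\frac12I(X_i)=e_i\le\eta .
\]
The matrix with entries $J_{ij}\av{Y_iY_j}$ therefore has absolute row sums at most $\rho\sqrt\eta$. By \eqref{IX}, the covariance matrix $C_{ij}=\av{X_iX_j}-p_ip_j$ has norm at most $Q:=2(\eta+\rho\sqrt\eta)/\Delta$. Its rows then have Euclidean norm at most $Q$, and the same row sum estimate gives
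\begin{equation}\label{JC}
\Bigl|\sum_{i,j}J_{ij}u_iu_jC_{ij}\Bigr|\le\rho Q\,|u|^2 .
\end{equation}

Let $M_l=\av{Z_u\psi_0,(H-E_0)^lZ_u\psi_0}$. Then $M_1=I(Z_u)$ and $\Delta^2M_1\le M_3$. Also $M_3=4I(Y_u)$, because $[H,Z_u]=2iY_u$. Choose $u_i=v_i/p_i$, where $v$ is a unit vector with $Jv=-\lambda v$. This choice keeps the large eigenvalues of $J$ out of \eqref{IY}, since $\sum_{i,j}J_{ij}u_iu_jp_ip_j=-\lambda$. If $\eta<1$, then $(1-\eta)|u|^2\le\sum_iu_i^2p_i\le1/(1-\eta)$. Equations \eqref{IZ} and \eqref{IY}--\eqref{JC} now give
\begin{equation}\label{M31}
\frac{\Delta^2}4\le\frac{M_3}{4M_1}\le1-\lambda(1-\eta)+\frac{\eta+\rho Q}{1-\eta}\le(1-\lambda)_++\eta+\frac{\eta+\rho Q}{1-\eta}.
\end{equation}
If $\Delta\le4q$, then \eqref{up} already holds. Otherwise $\eta\le q^2\le\frac1{16}$, $Q\le\frac34q$ and $\rho Q\le\frac38q^2$. In that case \eqref{M31} gives $\Delta^2\le4(1-\lambda)_++10q^2$. This completes the proof of \eqref{up}.

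\medskip
The same moments determine the longitudinal susceptibility matrix $\chi_{ij}=-\partial^2E_0/\partial h_i\partial h_j$. Second order perturbation theory gives $u\cdot\chi u=2M_{-1}$, where the ground state is omitted from the sum. Equation \eqref{IZ} holds in any fields, and $M_{-1}\le M_1/\Delta^2$. Restoring $\Gamma$, for $\rho\le\Gamma/8$ we obtain
\begin{equation}\label{chi}
\|\chi\|\le\frac{4\Gamma}{\Delta^2}\le\frac1{\Gamma-\lambda-\frac94\Gamma^{-1/3}\rho^{4/3}}
\end{equation}
for all $h$, whenever the last denominator is positive. At $h=0$, the inequality $M_{-1}\ge M_1^2/M_3$ and \eqref{M31} give a matching lower bound. Along any sequence of models with fixed $\Gamma$, $\rho\to0$ and $\lambda\to\lambda_\infty<\Gamma$, we have $\eta,Q\to0$ by \eqref{low}, and therefore $\|\chi\|\to1/(\Gamma-\lambda_\infty)$. The choice $P=0$, $F=\lambda_{\max}(J)-J$ in \eqref{split} recovers the zero temperature bound of \cite{MW26}.

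Two distinct models appear in \cite{CI}. In the first, all pairs interact, with $J_{ij}=2J_0/N$ and $J_0>0$. Here $\lambda=2J_0/N$ and $\rho\le2J_0/\sqrt N$. Thus $\Delta\to2\Gamma$ at $h=0$ for every $\Gamma>0$, even if $J_0$ grows like $o(\sqrt N)$, and no longitudinal fields can lower this limit. This agrees with the absence of order noted in \cite{CIC}. In the second model, only spins on opposite sublattices interact. The self-consistency equations of \cite{CI} correspond to $J_{ij}=4J_0/N$ on these pairs, so that $\lambda=2J_0$ and $\rho^2=8J_0^2/N$. At $h=0$,
\[
\Delta^2=4\Gamma(\Gamma-2J_0)_++O(N^{-2/3}).
\]
The gap therefore closes at the N\'eel point $\Gamma_N=2J_0$ found in \cite{CI}, and $\|\chi\|\to1/(\Gamma-\Gamma_N)$ above it. The value $\sqrt{4J_0^2+\Gamma^2}$ given there for the gap is the magnitude of the molecular field in a saturated N\'eel state, and is the gap of neither model. For $\Gamma>\Gamma_N$ the gap stays open in every realisation of the random fields considered in \cite{CDI}.

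Now take the antiferromagnet on any graph of maximum degree $d$ whose adjacency matrix has least eigenvalue $-\nu$. With coupling $J_0/d$ on each bond we have $\rho=J_0/\sqrt d$. Hence at $h=0$
\[
\Delta^2=4\Gamma\,(\Gamma-J_0\nu/d)_++O(d^{-2/3}),
\]
uniformly in $N$ and in the graph, however frustrated it is. With coupling $J_0$ on each bond, \eqref{low} gives $\Delta\ge\frac32\Gamma$ in all longitudinal fields once $\Gamma\ge J_0\max(8\sqrt d,4\nu)$. On a non-bipartite Ramanujan graph, $\Gamma\ge8J_0\sqrt d$ thus suffices, although the spectral width exceeds $J_0d$. As a last example, let $J_{ij}=J_0(1+|x_i-x_j|^2)^{-\alpha/2}$ on any finite set of sites $x_i\in\mathbb Z^n$. This kernel is a mixture of Gaussians, so $\lambda\le J_0$. For $\alpha>n/2$, $\rho$ is bounded too. A gap uniform in the volume follows above a fixed transverse field, including in the range $n/2<\alpha\le n$, where $\|J\|$ diverges with the volume.

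\medskip
To summarise, every family of couplings with $\rho\to0$ and $\lambda\to\lambda_\infty$ has the limiting gap $2\sqrt{\Gamma(\Gamma-\lambda_\infty)_+}$ at $h=0$. Its quantum critical point, defined by the closing of the gap, is $\Gamma=\lambda_\infty$. Above this point no longitudinal fields can close the gap. The spin wave formula, which was proved in \cite{MW23} for collective spins in the limit $N\to\infty$, thus holds for all Ising couplings at every $N$, up to the error in \eqref{low} and \eqref{up}. For the Curie--Weiss ferromagnet $\rho$ is of order $N^{-1/2}$, and the critical gap is known to scale as $N^{-1/3}$ \cite{LMG}. That law, which we have not rederived, gives $\Delta^2\propto\rho^{4/3}$, so the exponent in \eqref{up} cannot be improved. Our results concern zero temperature only. For $\Gamma<\lambda$ they show that the lowest splitting is small, but do not give the gap above a nearly degenerate ground multiplet.

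\vspace{5.0mm}

\end{document}
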